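\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wto}{\rightharpoonup}

\title[Scattering of 3d cubic NLS at arbitrary energy]
{A sharp condition for scattering of the 3d cubic nonlinear Schr\"odinger equation at arbitrary energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $H^1$ solutions of the focusing 3d cubic NLS $i\partial_tu+\Delta u+|u|^2u=0$ that exist for all positive times. We assume nothing about their size, symmetry or decay, and we do not assume that they are bounded in $H^1$. Every such solution has a free radiation term. Let $m$, $p$, $e$ be the mass, momentum and energy that this term does not carry, and let $\Lambda=(me-\frac12|p|^2)/(M[Q]E[Q])$, where $Q$ is the ground state. We prove that the solution scatters if and only if $\Lambda<1$, that it resolves into radiation and one ground state soliton if and only if $\Lambda=1$, and that no solution has $1<\Lambda<1+\epsilon_*$, where $\epsilon_*>0$ is an absolute constant. For radial solutions we identify $\Lambda$ with a time average of the potential energy. In particular, a global radial solution of any energy scatters if and only if the time average of $M[u]\|u(t)\|_{L^4}^4$ is smaller than $M[Q]\|Q\|_{L^4}^4$.
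\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of solutions of the focusing cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+|u|^2u=0,\qquad (x,t)\in\R^3\times\R .
\end{equation}
Each $u_0\in H^1$ generates a unique maximal solution, which is continuous in time with values in $H^1$ (see Cazenave \cite{Caz}). It conserves the mass, momentum and energy
$$
M[u]=\|u\|_2^2,\qquad P[u]=\I\int\bar u\,\nabla u\,dx,\qquad E[u]=\tfrac12G[u]-\tfrac14\|u\|_4^4 ,
$$
where $G[u]=\|\nabla u\|_2^2$ and $\|\cdot\|_q$ is the norm of $L^q$. Besides translations and phase rotations, we use two invariances of the equation:
\begin{itemize}
\item \textit{Scaling}: $u\mapsto\lambda u(\lambda x,\lambda^2t)$, for $\lambda>0$.
\item \textit{Galilean boosts}: $u\mapsto e^{ix\cdot\xi}e^{-it|\xi|^2}u(x-2\xi t,t)$, for $\xi\in\R^3$.
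\end{itemize}
Both preserve $M[u]E[u]-\frac12|P[u]|^2$.

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-Q+\Delta Q+Q^3=0$. Put
$$
\Phi_{\omega,\xi}(x)=e^{ix\cdot\xi}\sqrt\omega\,Q(\sqrt\omega\,x),\qquad\omega>0,\ \xi\in\R^3 .
$$
The functions $e^{it(\omega+|\xi|^2)}\Phi_{\omega,\xi}(x-2\xi t)$ solve \eqref{E:NLS}; these are the ground state solitons. A solution \textit{scatters} (forward in time) if $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to+\infty$.

Holmer--Roudenko \cite{HR08} proved that a radial solution with $M[u]E[u]<M[Q]E[Q]$ scatters if $M[u]G[u_0]<M[Q]G[Q]$, and blows up in finite time if $M[u]G[u_0]>M[Q]G[Q]$. The radial assumption was removed from the first statement by Duyckaerts--Holmer--Roudenko \cite{DHR}, and recently from the second by Yang \cite{Y}. The bound on $M[u]E[u]$ is far from necessary for scattering, since free waves of any size are allowed as asymptotic states. One expects that only the part of the solution which is not radiated should be compared with $Q$. Our main result confirms this for every global solution, and describes what happens at and slightly above the threshold.

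\begin{theorem}\label{T:main}
There is $\epsilon_*>0$ with the following property. Let $u$ be any $H^1$ solution of \eqref{E:NLS} on $[0,+\infty)$. Then $e^{-it\Delta}u(t)$ converges weakly in $L^2$, as $t\to+\infty$, to some $\phi_+\in H^1$. Set
$$
m=M[u]-M[\phi_+],\qquad p=P[u]-P[\phi_+],\qquad e=E[u]-\tfrac12G[\phi_+],
$$
$$
\Lambda=\frac{me-\frac12|p|^2}{M[Q]E[Q]} .
$$
\begin{enumerate}
\item\label{I:avg} We have $m\ge0$, $e\ge0$, and
\begin{equation}\label{E:avg}
\limsup_{T\to+\infty}\frac mT\int_0^T\|u(t)\|_4^4\,dt\le\Lambda\,M[Q]\|Q\|_4^4 .
\end{equation}
\item\label{I:scat} The solution scatters if and only if $\Lambda<1$. In that case $m$, $p$, $e$ and $\Lambda$ all vanish.
\item\label{I:sol} If $1\le\Lambda<1+\epsilon_*$, then $\Lambda=1$, and
\begin{equation}\label{E:resolution}
\lim_{t\to+\infty}\big\|u(t)-e^{it\Delta}\phi_+-e^{i\theta(t)}\Phi_{\omega,\xi}(\cdot-y(t))\big\|_{H^1}=0 .
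\end{equation}
Here $\omega=(M[Q]/m)^2$, $\xi=p/m$, and $\theta$, $y$ are $C^1$ functions with $\dot\theta\to\omega+|\xi|^2$ and $\dot y\to2\xi$. Conversely, \eqref{E:resolution} implies $\Lambda=1$.
\end{enumerate}
\end{theorem}

Thus $\Lambda\in\{0,1\}\cup[1+\epsilon_*,+\infty)$, and soliton resolution holds whenever $\Lambda<1+\epsilon_*$, however large $M[u]E[u]$ may be. The boundedness of $u$ in $H^1$ is then part of the conclusion.

By \eqref{I:avg}, $\Lambda\le M[u]E[u]/(M[Q]E[Q])$. Hence every global solution with $M[u]E[u]<M[Q]E[Q]$ scatters. This contains both halves of the dichotomy above, because the sign of $M[u]G[u(t)]-M[Q]G[Q]$ is then independent of $t$, and it is negative for large $t$ if $u$ scatters. (Our proof uses \cite{DHR} and the method of \cite{Y}, so it does not replace them.)

In the radial setting of \cite{HR08}, \eqref{E:avg} is an equality. This gives a criterion which does not refer to $\phi_+$.

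\begin{theorem}\label{T:radial}
Let $u$ be a radial $H^1$ solution on $[0,+\infty)$. Then
\begin{equation}\label{E:loc}
\lim_{R\to+\infty}\ \limsup_{t\to+\infty}\int_{|x|>R}\big|\nabla\big(u(t)-e^{it\Delta}\phi_+\big)\big|^2dx=0 ,
\end{equation}
and the limit $\bar N=\lim_{T\to+\infty}\frac1T\int_0^T\|u(t)\|_4^4\,dt$ exists and equals $8e$. Consequently:
\begin{enumerate}
\item $u$ scatters if and only if $M[u]\bar N<M[Q]\|Q\|_4^4$.
\item If $M[u]\bar N<(1+\epsilon_*)M[Q]\|Q\|_4^4$, then $u$ scatters or satisfies \eqref{E:resolution}.
\end{enumerate}
\end{theorem}

The number $\Lambda$ can also be estimated from the initial data, by discarding an outgoing part of any size.

\begin{corollary}\label{C:data}
Given $A,\delta>0$, there is $\eta>0$ such that the following holds. Let $u_0=v_0+\varphi$, where $\|v_0\|_{H^1}+\|\varphi\|_{H^1}\le A$ and $\varphi$ is a Schwartz function with $\|e^{it\Delta}\varphi\|_{W^{2,\infty}}\le\eta(1+t)^{-5/4}$ for $t\ge0$. If
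$$
M[v_0]E[v_0]\le(1+\epsilon_*-\delta)M[Q]E[Q],
$$
then, forward in time, $u$ blows up in finite time, or scatters, or satisfies \eqref{E:resolution}. The last case cannot occur if $M[v_0]E[v_0]\le(1-\delta)M[Q]E[Q]$.
\end{corollary}

For instance, $\varphi=e^{is\Delta}\chi$ is allowed for any Schwartz function $\chi$, once $s$ is large.

We now describe the closest earlier work. Duyckaerts--Roudenko \cite{DR10} classified the solutions with $M[u]E[u]=M[Q]E[Q]$. Nakanishi--Schlag \cite{NS} classified the radial solutions with $M[u]E[u]$ slightly larger, by means of a one-pass theorem. Center-stable manifolds near the solitons were constructed by Schlag \cite{Sch} and Beceanu \cite{B2}. For radial data with $M[u]E[u]$ near the threshold, Theorem \ref{T:main} is contained in \cite{NS}.

At large energy, Duyckaerts--Roudenko \cite{DR15} gave criteria for data of finite variance. They also showed that a global solution scatters if $\limsup_{t\to+\infty}M[u]\|u(t)\|_4^4<M[Q]\|Q\|_4^4$. For radial solutions, Theorem \ref{T:radial} replaces this upper limit by a time average. Tao separated the radiation from solutions that are \textit{bounded} in $H^1$, for radial solutions of \eqref{E:NLS} in \cite{T04} and in dimensions at least five in \cite{T07}. For bounded radial solutions, \eqref{E:loc} follows from \cite{T04}. Jia \cite{J} obtained a large-data scattering criterion involving the ground state threshold, for bounded solutions of the $\dot H^{1/2}$-critical equation in dimensions at least five.

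The main difficulty is that a global solution might come arbitrarily close to blowing up, infinitely often, so that no compactness argument applies at the outset. Our key tool is the mass-adapted virial quantity introduced by Yang \cite{Y} and developed by Liu--Yang \cite{LY}. We add two things to it. First, we show that it tolerates a forcing term, so that it can be applied to $u$ minus a large free wave. Second, we localize its error to a region which, near a soliton, is very far from the soliton's center. This makes the virial inequality accurate enough for a one-pass argument in the spirit of \cite{NS}, and that argument bounds the $H^1$ norm when $\Lambda$ is below or near $1$. We then take weak limits. They radiate in neither time direction, and \cite{DHR,DR10} identify them as solitons. Finally, Beceanu's Strichartz estimate \cite{B1} upgrades closeness to a soliton to convergence.

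Our results stop short of a full classification. The constant $\epsilon_*$ is not explicit. The two-soliton solutions of C\^ote--Martel--Merle \cite{CMM} realize every $\Lambda>4$, so $\epsilon_*\le3$. We do not know whether any value in $[1+\epsilon_*,4)$ occurs, nor whether global solutions with $\Lambda\ge1+\epsilon_*$ must be bounded. Also, Theorem \ref{T:main}\eqref{I:sol} uses known spectral properties of $Q$ that were first verified with computer assistance. Parts \eqref{I:avg} and \eqref{I:scat} do not.

The paper is arranged as follows. In \S\ref{S:local}--\ref{S:ground} we collect what is needed from the local theory and about $Q$. The virial inequality is proved in \S\ref{S:virial}. In \S\ref{S:radiation} we construct $\phi_+$ and prove Theorem \ref{T:main}\eqref{I:avg}. Parts \eqref{I:scat} and \eqref{I:sol} are proved in \S\ref{S:compact} and \S\ref{S:rigidity}. Theorem \ref{T:radial} and Corollary \ref{C:data} are proved in \S\ref{S:ext}.

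\section{Local theory and Strichartz estimates}\label{S:local}

We write $\la f,g\ra=\int f\bar g$. We use the dispersive estimate $\|e^{it\Delta}f\|_\infty\lesssim|t|^{-3/2}\|f\|_1$ and the Strichartz estimates, including the endpoint. Solutions of \eqref{E:NLS} are unique in $L^\infty_tH^1_x$, and on compact subintervals of their lifespan they belong to $L^2_tW^{1,6}_x$; see \cite{Caz}.

We have $\|e^{it\Delta}f\|_{L^8_tL^4_x}\lesssim\|f\|_{\dot H^{1/2}}$. For $f\in H^1$, a density argument shows that $e^{it\Delta}f\to0$ in $L^3\cap L^4$ and in $H^1_{\rm loc}$ as $t\to\pm\infty$. Since $(\frac83,4)$ is an admissible pair,
\begin{equation}\label{E:interp}
\|e^{it\Delta}f\|_{L^8_{[0,\infty)}L^4_x}\lesssim\|f\|_2^{1/3}\,\sup_{t\ge0}\|e^{it\Delta}f\|_4^{2/3}.
\end{equation}

\begin{proposition}[Small data]\label{P:sd}
There is an absolute constant $\delta_{\rm sd}>0$ such that an $H^1$ solution on $[T,+\infty)$ scatters whenever $\|e^{it\Delta}u(T)\|_{L^8_{[0,\infty)}L^4_x}\le\delta_{\rm sd}$.
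\end{proposition}

\begin{proof}
By the $L^{4/3}\to L^4$ dispersive estimate and the Hardy--Littlewood--Sobolev inequality, $\|u\|_{L^8_tL^4_x}\le\delta_{\rm sd}+C\|u\|_{L^8_tL^4_x}^3$ on each interval $[T,T']$. By continuity, $\|u\|_{L^8_tL^4_x}\le2\delta_{\rm sd}$ on $[T,+\infty)$. The Strichartz estimates and the bound
$$
\||u|^2u\|_{L^{8/5}_tW^{1,4/3}_x}\lesssim\|u\|_{L^8_tL^4_x}^2\|u\|_{L^{8/3}_tW^{1,4}_x}
$$
then give scattering in $H^1$.
\end{proof}

We also recall Lions' lemma: if $f_n$ is bounded in $H^1$ and $f_n(\cdot+x_n)\wto0$ for every sequence $x_n$, then $\|f_n\|_4\to0$.

\section{Properties of the ground state}\label{S:ground}

Write $M_Q=M[Q]$, $E_Q=E[Q]$, $G_Q=G[Q]$. The Pohozaev identities give $G_Q=6E_Q$ and $\|Q\|_4^4=8E_Q$. Weinstein's sharp inequality \cite{W} reads
\begin{equation}\label{E:GN}
\|f\|_4^4\le\frac43\Big(\frac{M[f]G[f]}{M_QG_Q}\Big)^{1/2}G[f].
\end{equation}
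The distance to the orbit of $Q$ is denoted by
$$
d(f)=\min_{\theta,y}\|f-e^{i\theta}Q(\cdot-y)\|_{H^1}.
$$

\begin{theorem}[\cite{DHR,DR10}]\label{T:known}
Let $U$ solve \eqref{E:NLS}, with $M[U]\le M_Q$, $E[U]\le E_Q$ and $G[U(0)]\le G_Q$. Then $U$ is global, and either it scatters in at least one time direction, or $d(U(0))=0$.
\end{theorem}

Indeed, if $M[U]E[U]<M_QE_Q$, then \eqref{E:GN} forces $M[U]G[U(0)]<M_QG_Q$, and $U$ scatters by \cite{DHR}. Otherwise $M[U]=M_Q$ and $E[U]=E_Q$. If $G[U(0)]=G_Q$, then $U(0)$ optimizes \eqref{E:GN} and $d(U(0))=0$. If $G[U(0)]<G_Q$, then by \cite{DR10} either $U$ scatters or it is, up to symmetries, the special solution $Q^-$, which scatters in one direction.

\begin{lemma}[Stability]\label{L:stab}
There are $D_0\in(0,1]$ and $C_0>0$ such that, for $0<D\le D_0$, the conditions
$$
|M[f]-M_Q|\le D^2,\qquad E[f]\le E_Q+D^2,\qquad|G[f]-G_Q|\le D
$$
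imply $d(f)\le C_0D$.
\end{lemma}

\begin{proof}
For small $D$, $f$ nearly optimizes \eqref{E:GN}, so $d(f)$ is small by the compactness of optimizing sequences (see \cite[\S2]{DR10}). We may therefore write $f=e^{i\theta}(Q+h)(\cdot-y)$, where $h=h_1+ih_2$ is small in $H^1$, $\int h_1\nabla Q=0$ and $\int h_2Q=0$. Let
$$
B(h)=\int|\nabla h|^2+|h|^2-3Q^2h_1^2-Q^2h_2^2 .
$$
By \cite[\S2]{DR10}, $B$ is coercive in $H^1$ under these orthogonality conditions together with $\int h_1\Delta Q=0$. Hence $B(h)\ge c\|h\|_{H^1}^2-C|\int h_1\Delta Q|^2$. Since $Q$ is a critical point of $E+\frac12M$, we have $B(h)\le3D^2+C\|h\|_{H^1}^3$. Finally, $G[f]-G_Q=-2\int h_1\Delta Q+G[h]$. Combining these gives $\|h\|_{H^1}^2\lesssim D^2+\|h\|_{H^1}^3$.
\end{proof}

The rest of this section is used only in \S\ref{S:rigidity}. The linearization of \eqref{E:NLS} at $e^{it}Q$ is the real-linear operator
$$
\cA h=i(\Delta h-h+2Q^2h+Q^2\bar h).
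$$
It is skew-symmetric for the form $\Omega(f,g)=\I\la f,g\ra$. Its discrete spectrum consists of $0$ and two simple real eigenvalues $\pm e_0$, with Schwartz eigenfunctions $Y_\pm$. The generalized kernel is spanned by the eight functions
\begin{equation}\label{E:tangent}
i\Phi_{\omega,\xi},\qquad\partial_{x_k}\Phi_{\omega,\xi},\qquad\partial_\omega\Phi_{\omega,\xi},\qquad\partial_{\xi_k}\Phi_{\omega,\xi}
\end{equation}
at $(\omega,\xi)=(1,0)$, and $\Omega$ is nondegenerate on their span. The essential spectrum, endpoints included, contains no eigenvalue or resonance. For these facts see \cite{Sch,MS,CHS} and the account in \cite{B2}; for embedded eigenvalues see also \cite{K}. Let $P_d$ be the spectral projection onto the ten-dimensional discrete subspace. It is the $\Omega$-orthogonal projection onto that subspace.

\begin{proposition}[Beceanu {\cite[\S1.2]{B1}}]\label{P:Bec}
There are $\delta_B,C>0$ with the following property. Let $I=[T,T']$, and let $\alpha:I\to\R$ and $\beta:I\to\R^3$ satisfy $|\alpha|+|\beta|\le\delta_B$. If $z\in C_IL^2\cap L^2_IL^6$ solves
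$$
\partial_tz=\cA z+i\alpha z+\beta\cdot\nabla z+f ,
$$
then\footnote{The estimate is stated in \cite{B1} without restriction to a finite interval. To obtain this version, apply it to $(1-P_d)z$, continued beyond $T'$ with $\alpha$, $\beta$ and the forcing set to zero. On $I$ this function solves the same equation, with forcing $(1-P_d)f$ plus a finite rank commutator of size $O(\delta_B\|z\|_6)$. The commutator is absorbed on the left.}
$$
\|z\|_{L^2_IL^6}\le C\big(\|z(T)\|_2+\|f\|_{L^2_IL^{6/5}}+\|P_dz\|_{L^2_IL^6}\big).
$$
\end{proposition}

\section{A virial inequality with forcing}\label{S:virial}

The multiplier in this section, its monotonicity in time, and the maximal function estimate are due to Yang \cite{Y}, and to Liu--Yang \cite{LY} in the $H^1$ setting. We give proofs because we need Lemma \ref{L:proj}(b) and a localized error term.

For $\mu\in C_0(\R)$ define
$$
\mu_r(s)=2\int_0^1(1-\sigma)\mu(s+r\sigma)\,d\sigma,\qquad\mu^*=\sup_{r\ne0}\mu_r\ge\mu .
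$$
Let $\mathcal F$ be the set of bounded $F\in C^1(\R)$ with $F'\in C_0(\R)$. For $F\in\mathcal F$ and $b>0$, let $H(s)=\int_0^sF-\frac12bs^2$, and let $\hat H$ be its least concave majorant. Put $\Pi_bF(s)=bs+\hat H'(s)$.

\begin{lemma}[Projection]\label{L:proj}
Let $F,\tilde F\in\mathcal F$.
\begin{enumerate}
\item[(a)] $\Pi_bF$ is Lipschitz. Its derivative is $b$ on $\{(F')^*>b\}$ and $F'$ almost everywhere else.
\item[(b)] $\inf F\le\Pi_bF\le\sup F$, and $\|\Pi_b\tilde F-\Pi_bF\|_\infty\le\|\tilde F-F\|_\infty$.
\item[(c)] If $\tilde F-F\in L^2$, then $\|\Pi_b\tilde F-\Pi_bF\|_2^2\le\la\Pi_b\tilde F-\Pi_bF,\tilde F-F\ra$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taylor's formula gives
$$
H(s+r)-H(s)-rH'(s)=\tfrac12r^2\big((F')_r(s)-b\big).
$$
Thus $\Gamma=\hat H-H\ge0$ is positive exactly on $\{(F')^*>b\}$. This set is bounded, because $|(F')_r|\le4\|F\|_\infty/|r|$ and $F'\in C_0$. The function $\hat H$ is affine on each component of this set and tangent to $H$ elsewhere. This proves (a).

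Part (b) follows from the formula for the slope of a least concave majorant,
$$
\Pi_bF(s)=bs+\inf_{s_1<s}\ \sup_{s_2>s}\ \frac1{s_2-s_1}\int_{s_1}^{s_2}(F(\sigma)-b\sigma)\,d\sigma ,
$$
since it shows that $\Pi_b$ preserves order and commutes with the addition of constants, and $\Pi_b0=0$.

For (c), note that $\Pi_bF-F=\Gamma'$ has compact support and $(\Pi_b\tilde F)'\le b$. Therefore
$$
\la F-\Pi_bF,\ \Pi_b\tilde F-\Pi_bF\ra=\int\Gamma\,\big((\Pi_b\tilde F)'-b\big)\le0 .
$$
Add the same inequality with $F$ and $\tilde F$ exchanged.
\end{proof}

Fix $L\ge1$ and $0<a\le1/L$, and let $a_1=ae^{-L}$. For $F\in\mathcal F$ set
$$
\Psi F=\frac1L\int_{a_1}^a\frac{\Pi_bF}b\,\frac{db}b .
$$
We denote by $\cM$ the uncentered Hardy--Littlewood maximal operator on $\R$.

\begin{lemma}[Multiplier]\label{L:mult}
Let $\mu=f^2$ with $0\le f\in H^1(\R)$. Let $F(s)=\int_{-\infty}^s\mu$, $\psi=\Psi F$ and $Z=\{\mu^*<a\}$. Then $0\le\psi\le\|\mu\|_1/a_1$ and $0\le\psi'\le1$, with $\psi'=1$ off $Z$. Moreover $\psi''\in L^2$, and
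$$
|\psi''\mu'|\le\frac{14}L\,\mathbf 1_Z\,|f'|\,\cM f'\qquad\text{a.e.}
$$
\end{lemma}

\begin{proof}
Let $\bar\mu_r(s)=\int_0^1\mu(s+r\sigma)\,d\sigma$. Then
\begin{equation}\label{E:mubar}
\bar\mu_r\le2\mu_{2r}\le2\mu^* ,
\end{equation}
and $|\bar\mu_r^{1/2}-f|\le|r|\,\cM f'$. Since $\mu_r'=\frac2r(\bar\mu_r-\mu)$, it follows that $|\mu_r'|\le5\sqrt{\mu^*}\,\cM f'$. The right side lies in $L^2$ and does not depend on $r$. So $\mu^*$ is locally absolutely continuous and $|(\mu^*)'|\le5\sqrt{\mu^*}\,\cM f'$.

The bounds on $\psi$ and $\psi'$ follow from Lemma \ref{L:proj}. With $\tilde\mu=\min(a,\max(\mu^*,a_1))$, part (a) of that lemma gives
$$
L\psi'=\log(\tilde\mu/a_1)+\mu\,(\tilde\mu^{-1}-a^{-1}).
$$
Off $Z$ we have $\psi'=1$, and $\psi''=0$ a.e. On $Z$ we have $\mu\le\tilde\mu$, so
$$
L|\psi''|\le(|\tilde\mu'|+|\mu'|)/\tilde\mu\le7\,\tilde\mu^{-1/2}\,\cM f' .
$$
Now use $\tilde\mu\ge a_1$, and $|\mu'|\le2\tilde\mu^{1/2}|f'|$ on $Z$.
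\end{proof}

Let $v\in H^1(\R^3)$ and $k\in\{1,2,3\}$, and denote by $x'$ the two variables other than $x_k$. Define
$$
\mu_{(k)}(x_k)=\int|v|^2\,dx',\qquad j_k(x_k)=\I\int\bar v\,\partial_kv\,dx' .
$$
The function $f=\sqrt{\mu_{(k)}}$ belongs to $H^1(\R)$, and $|f'|^2\le\int|\partial_kv|^2dx'$. Let $\psi_k$ be the multiplier that Lemma \ref{L:mult} attaches to $\mu_{(k)}$. Let $Z_k=\{x\in\R^3:\mu_{(k)}^*(x_k)<a\}$, and set
$$
\cJ[v]=\sum_{k=1}^3\int_\R\psi_k\,j_k .
$$
Then
\begin{equation}\label{E:Jbound}
|\cJ[v]|\le\frac3{a_1}M[v]\,\|\I(\bar v\nabla v)\|_1\le\frac3{a_1}M[v]^{3/2}G[v]^{1/2}.
\end{equation}
Below, $\partial_t^+$ is the upper right Dini derivative. Recall that if a continuous function has its Dini derivative bounded above by a continuous function, then the inequality may be integrated.

\begin{proposition}[Virial inequality]\label{P:virial}
Let $u$ be an $H^1$ solution of \eqref{E:NLS} and let $\varphi\in H^1$. Put $v=u-e^{it\Delta}\varphi$ and $g=|v|^2v-|u|^2u$. Then $\cJ[v(t)]$ is continuous in $t$, and, with an absolute constant $C_1\ge1$,
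\begin{equation}\label{E:virial}
\begin{aligned}
\partial_t^+\cJ[v]\le{}&6E[v]-G[v]+\frac{C_1}L\|\nabla v\|_2\max_k\|\nabla v\|_{L^2(Z_k)}\\
&+C_1\|g\|_2\Big(\|v\|_2+\frac{M[v]}{a_1}\|\nabla v\|_2\Big).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
We have $i\partial_tv+\Delta v+|v|^2v=g$, with $g\in C_tL^2$ and $\bar vg\in C_tW^{1,1}$. Fix $k$ and drop it from the notation $\mu$, $F$, $j$, $\psi$. The maps $t\mapsto F\in L^\infty$, $t\mapsto j\in L^1\cap L^2$ and $t\mapsto\mu'\in L^2$ are continuous. So $\cJ$ is continuous, by Lemma \ref{L:proj}(b). The local conservation of mass reads
$$
\partial_t\mu+2j'=S,\qquad S=2\I\int\bar vg\,dx'\in C_tW^{1,1}(\R).
$$

Fix $t$ and a small $\tau>0$. Let $\bar j$ be the average of $j$ over $[t,t+\tau]$, and let $\tilde F=F(t)-2\tau\bar j$. Then $F(t+\tau)-\tilde F$ is a primitive of $\int_t^{t+\tau}S$. Hence $\tilde F\in\mathcal F$ and
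\begin{equation}\label{E:source}
\|F(t+\tau)-\tilde F\|_\infty\le2\int_t^{t+\tau}\|v\|_2\|g\|_2 .
\end{equation}
We split the increment of $\int\psi j$ over $[t,t+\tau]$ as
$$
\la\psi(t),j(t+\tau)-j(t)\ra+\la\Psi\tilde F-\psi(t),j(t+\tau)\ra+\la\psi(t+\tau)-\Psi\tilde F,j(t+\tau)\ra .
$$

By Lemma \ref{L:proj}(c), $\la\Psi\tilde F-\psi(t),\bar j\ra\le0$ and $\|\Psi\tilde F-\psi(t)\|_2=O(\tau)$. So the second term is at most $o(\tau)$. By Lemma \ref{L:proj}(b) and \eqref{E:source}, the third term is at most $2\tau a_1^{-1}M[v]\|g\|_2\|\nabla v\|_2+o(\tau)$.

For the first term we use the momentum identity with the time-independent weight $\psi=\psi(t)$:
\begin{align*}
\frac d{dt}\int\psi j={}&2\int\psi'|\partial_kv|^2\,dx-\frac12\int\psi'|v|^4\,dx+\frac12\int_\R\psi''\mu'\\
&+\Rea\int\bar g\,(2\psi\,\partial_kv+\psi'v)\,dx .
\end{align*}
It is obtained by mollifying $v$ and $\psi$, since $|v|^2v,\,g\in C_tL^2$, $\psi,\psi'\in L^\infty$ and $\psi''\in L^2$. By Lemma \ref{L:mult}, the first two terms on the right are at most
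$$
2\|\partial_kv\|_2^2-\tfrac12\|v\|_4^4+\tfrac12\int_{Z_k}|v|^4 .
$$
The two-dimensional Gagliardo--Nirenberg inequality on the planes $x_k=\text{const}$, together with $\mu<a\le1/L$ on $Z_k$, gives $\int_{Z_k}|v|^4\lesssim L^{-1}\|\nabla v\|_{L^2(Z_k)}^2$. By Lemma \ref{L:mult} and the maximal inequality,
$$
\int_\R|\psi''\mu'|\lesssim L^{-1}\|\nabla v\|_{L^2(Z_k)}\|\nabla v\|_2 .
$$
The term containing $g$ is estimated by Cauchy--Schwarz. Now sum over $k$ and use $2G[v]-\frac32\|v\|_4^4=6E[v]-G[v]$.
\end{proof}

\section{The radiation}\label{S:radiation}

In this section $u$ is any $H^1$ solution on $[0,+\infty)$, and constants may depend on $u$.

\begin{proposition}[Existence of the radiation]\label{P:rad}
There is $C_*$, depending only on an upper bound for $\|u_0\|_{H^1}$, such that
\begin{equation}\label{E:window}
\int_t^{t+1}\big(G[u(s)]+\|u(s)\|_4^4+\|u(s)\|_3^3\big)\,ds\le C_*\qquad\text{for all }t\ge0 .
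\end{equation}
Moreover, $e^{-it\Delta}u(t)$ converges weakly in $L^2$ to some $\phi_+\in H^1$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{P:virial} with $\varphi=0$, $L=2C_1$ and $a=1/L$. With $A=6|E[u]|+1$, and with $B=B(M[u])$ given by \eqref{E:Jbound},
$$
\partial_t^+\cJ\le A-\tfrac12G[u]\le A-\cJ^2/(2B).
$$
Hence $\cJ(t)\le\max(\cJ(0),2\sqrt{AB})$. If $\cJ<-2\sqrt{AB}$ at some time, then $\partial_t^+\cJ\le-\cJ^2/(4B)$ from that time on, and $\cJ$ reaches $-\infty$ in finite time. This is impossible, so $\cJ$ is bounded. Integrating the first inequality bounds $\int_t^{t+1}G[u]$. The remaining terms in \eqref{E:window} are controlled by $\|u\|_4^4=2G[u]-4E[u]$ and $\|u\|_3^3\le\|u\|_2\|u\|_4^2$.

For a Schwartz function $\varphi$ we have
\begin{equation}\label{E:cook}
\frac d{dt}\la e^{-it\Delta}u,\varphi\ra=i\la|u|^2u,e^{it\Delta}\varphi\ra .
\end{equation}
The right side is $O\big((1+t)^{-3/2}\|u\|_3^3\big)$, which is integrable by \eqref{E:window}. This gives the weak limit in $L^2$. It lies in $H^1$ because, by \eqref{E:window}, every interval of length one contains a time at which $G[u]\le C_*$.
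\end{proof}

We call $t$ a \textit{good time} if $G[u(t)]\le C_*$. From now on we write
$$
w(t)=u(t)-e^{it\Delta}\phi_+ .
$$

\begin{lemma}[Decoupling]\label{L:dec}
Let $\varphi$ be a Schwartz function, let $v$, $g$ be as in Proposition \ref{P:virial}, and let $e_\varphi=e+\frac12G[\phi_+-\varphi]$. As $t\to+\infty$,
\begin{gather}
M[v]=m+M[\phi_+-\varphi]+o(1),\qquad\|u\|_4^4=2G[v]-4e_\varphi+o(1),\label{E:dec1}\\
|E[v]-e_\varphi|+\|g\|_2=o(1)\,(1+G[v])^{1/2}.\label{E:dec2}
\end{gather}
Furthermore $M[w]\to m$, $P[w]\to p$, and
\begin{equation}\label{E:dec3}
\big|E[w]-e\big|+\big|\|u\|_4^4-2G[w]+4e\big|=o(1)\,(1+G[w]).
\end{equation}
\end{lemma}

\begin{proof}
Expand the squares and use the weak convergence in $L^2$, tested against $\varphi$, $\Delta\varphi$, $\phi_+$ and $\nabla\phi_+$. This gives the limits of $M[v]$, $M[w]$ and $P[w]$, and also
$$
G[v]-G[u]\to G[\phi_+-\varphi]-G[\phi_+].
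$$
Since $\|u\|_4^4=2G[u]-4E[u]$, we obtain \eqref{E:dec1}. Let $\ell=e^{it\Delta}\varphi$. Then
$$
\big|\|v\|_4^4-\|u\|_4^4\big|+\|g\|_2\lesssim\|\ell\|_\infty\big(\|u\|_4^2+\|\ell\|_4^2\big),
$$
and \eqref{E:dec2} follows from \eqref{E:dec1} and $\|\ell\|_\infty\to0$.

Finally, $\|v-w\|_{H^1}=\|\phi_+-\varphi\|_{H^1}$ for all $t$, and $\|v\|_4^4\lesssim1+G[v]$ by \eqref{E:dec2}. Letting $\varphi\to\phi_+$ in $H^1$ gives \eqref{E:dec3}.
\end{proof}

In particular $m\ge0$. Next we show that
\begin{equation}\label{E:mzero}
u\text{ scatters}\iff m=0\iff(m,p,e)=(0,0,0).
\end{equation}
If $u$ scatters, then $w\to0$ in $H^1$, so $m$, $p$ and $e$ vanish by Lemma \ref{L:dec}. If $m=0$, then $w\to0$ in $\dot H^{1/2}$ along good times. The $L^8_{[T,\infty)}L^4_x$ norm of $e^{it\Delta}\phi_+$ tends to $0$ as $T\to+\infty$. So Proposition \ref{P:sd} applies at a large good time, and $u$ scatters.

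Scaling and boosts act on $\phi_+$ as they act on initial data. They send $(m,p,e)$ to
$$
(m/\lambda,\ p,\ \lambda e)\qquad\text{and}\qquad(m,\ p+m\xi,\ e+\xi\cdot p+\tfrac12m|\xi|^2),
$$
respectively, and so they preserve $\Lambda$. We say that $u$ is \textit{normalized} if $m=M_Q$ and $p=0$; then $e=\Lambda E_Q$. By \eqref{E:mzero}, a normalized solution does not scatter, and every solution that does not scatter can be normalized.

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{I:avg}]
Let $\varphi$ be a Schwartz function, $L>C_1$ and $a=1/L$. By \eqref{E:virial} and Lemma \ref{L:dec},
$$
\partial_t^+\cJ[v]\le6e_\varphi-(1-C_1/L)\,G[v]+o(1)(1+G[v]).
$$
Integrate from $0$ to a good time in $[T,T+1]$, at which $\cJ[v]=O(1)$. Using \eqref{E:window}, and then letting $L\to+\infty$, we get
$$
\limsup_{T\to+\infty}\frac1T\int_0^TG[v]\,dt\le6e_\varphi .
$$
By \eqref{E:dec1}, the upper time average of $\|u\|_4^4$ is at most $8e_\varphi$. Letting $\varphi\to\phi_+$, it is at most $8e$, and so $e\ge0$. If $m>0$, apply this to the boost of $u$ with $\xi=-p/m$, which has the same $L^4$ norm. Since $\|Q\|_4^4=8E_Q$, we obtain \eqref{E:avg}. If $m=0$, both sides of \eqref{E:avg} vanish by \eqref{E:mzero}.
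\end{proof}

\section{Compactness}\label{S:compact}

We show that $w(t)$ stays near the orbit of $Q$ when $u$ is normalized and $\Lambda$ is at most slightly above $1$. The first step is an upper bound for the gradient.

\begin{proposition}[No return]\label{P:noreturn}
For each $\delta\in(0,1)$ there is $\epsilon>0$ such that every normalized solution with $e\le E_Q+\epsilon$ satisfies
$$
\limsup_{t\to+\infty}G[w(t)]\le G_Q+\delta .
$$
\end{proposition}

\begin{proof}
Here $C$ and $c$ denote absolute constants. Decrease $D_0$, if necessary, so that $\|h\|_{H^1}\le C_0D_0$ implies
\begin{equation}\label{E:slab}
\int_{|x_k|\le1}|Q+h|^2\ge c_0>0\qquad(k=1,2,3).
\end{equation}
Fix the absolute constant
$$
L=4C_1\max\big(1+G_Q/D_0,\ (C_0+1)(G_Q+1)^{1/2}\big).
$$
Let $\eta\in(0,\delta/4)$ be small, depending on $\delta$, and put $a=\sqrt\eta$ and $\epsilon=\eta^2/4$. Choose a Schwartz function $\varphi$ with $\|\varphi-\phi_+\|_{H^1}\le\eta/2$. Let $v=u-e^{it\Delta}\varphi$ and $D(t)=G[v(t)]-G_Q$. By Lemma \ref{L:dec} there is $T$ such that, for $t\ge T$,
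\begin{equation}\label{E:late}
|M[v]-M_Q|\le\eta^2,\qquad|E[v]-e|\le\tfrac14\eta^2(1+D_+),\qquad\|g\|_2\le1+D_+ ,
\end{equation}
and such that the last term in \eqref{E:virial} is at most $\eta^2(1+D_+)$. In particular, Lemma \ref{L:stab} gives
\begin{equation}\label{E:dD}
d(v(t))\le C_0D(t)\qquad\text{if }t\ge T\text{ and }\eta\le D(t)\le D_0 .
\end{equation}

\textit{Step 1. If $t\ge T$ and $D(t)\ge\eta$, then $\partial_t^+\cJ[v]\le-\frac12D$.}
Since $6E_Q=G_Q$, the right side of \eqref{E:virial} is at most
$$
-D+4\eta^2(1+D)+\mathcal E,\qquad\text{where}\quad\mathcal E=\frac{C_1}L\|\nabla v\|_2\max_k\|\nabla v\|_{L^2(Z_k)} .
$$
For small $\eta$ we have $4\eta^2(1+D)\le D/4$. It remains to show that $\mathcal E\le D/4$. If $D\ge D_0$, then $\mathcal E\le C_1L^{-1}(G_Q+D)\le D/4$.

Suppose $\eta\le D\le D_0$. By \eqref{E:dD}, $v=e^{i\theta}(Q+h)(\cdot-y)$ with $\|h\|_{H^1}\le C_0D$. Use \eqref{E:slab}, and \eqref{E:mubar} with $|r|=1+|s-y_k|$ and a suitable sign of $r$. This gives
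$$
\mu_{(k)}^*(s)\ge\frac{c_0}{4(1+|s-y_k|)} .
$$
Hence $Z_k\subset\{|x_k-y_k|>c_0/(4\sqrt\eta)-1\}$. Since $\nabla Q$ decays exponentially, $\|\nabla Q(\cdot-y)\|_{L^2(Z_k)}\le\eta$ for small $\eta$. Therefore $\|\nabla v\|_{L^2(Z_k)}\le(C_0+1)D$, and $\mathcal E\le D/4$ by the choice of $L$.

\textit{Step 2. Excursions above the level $\eta$ are finite and have small area.}
The inequality $D\ge\eta$ cannot hold on a half-line. Otherwise Step 1 would give $\cJ[v]\to-\infty$, whereas $\cJ[v]$ is bounded along good times. So we may increase $T$ and assume $D(T)<\eta$. Every component $(t_1,t_2)$ of $\{t>T:D(t)>\eta\}$ is then bounded, and $D(t_1)=D(t_2)=\eta$.

At $t_1$ and $t_2$ we have $d(v)\le C_0\eta$. Since $Q$ is real, this implies $\|\I(\bar v\nabla v)\|_1\le C\eta$. By \eqref{E:Jbound}, $|\cJ[v]|\le Ce^L\eta/a\le C\sqrt\eta$ at these two times. Step 1 now yields
\begin{equation}\label{E:area}
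\int_{t_1}^{t_2}D(t)\,dt\le C\sqrt\eta .
\end{equation}

\textit{Step 3. No excursion reaches the level $\delta/2$.}
If one does, it contains an interval $[t_3,t_4]$ on which $\delta/4\le D\le\delta/2$, with $D(t_3)=\delta/4$ and $D(t_4)=\delta/2$. By \eqref{E:late}, $\|v\|_4^4=2G[v]-4E[v]$ increases by at least $\delta/2-4\eta^2\ge\delta/4$ between $t_3$ and $t_4$. On this interval $\|v\|_{H^1}+\|\partial_tv\|_{H^{-1}}\le C$. Interpolating and using $H^{3/4}\subset L^4$, we get
$$
\|v(t_4)-v(t_3)\|_4\le C(t_4-t_3)^{1/8}.
$$
Thus $t_4-t_3\ge c\delta^8$, and the integral in \eqref{E:area} is at least $c\delta^9$. This is a contradiction if $\eta$ is small.

We conclude that $G[v(t)]\le G_Q+\delta/2$ for $t\ge T$. Since $\|v-w\|_{H^1}\le\eta$, the proposition follows.
\end{proof}

\begin{proposition}[Trapping]\label{P:trap}
For each $\delta>0$ there is $\epsilon>0$ such that every normalized solution with $e\le E_Q+\epsilon$ satisfies
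$$
\limsup_{t\to+\infty}d(w(t))\le\delta .
$$
\end{proposition}

\begin{proof}
Suppose this fails for some $\delta$. By Proposition \ref{P:noreturn} and Lemma \ref{L:dec}, there are normalized solutions $u_n=w_n+\ell_n$, where $\ell_n$ is the radiation, such that $\limsup_{t\to+\infty}d(w_n(t))>\delta$. Moreover there are times $T_n$ such that, on $[T_n,+\infty)$,
\begin{gather}
|M[w_n]-M_Q|\le\tfrac1n,\qquad G[w_n]\le G_Q+\tfrac1n,\qquad E[w_n]\le E_Q+\tfrac1n,\label{E:wn}\\
\|\ell_n\|_{L^\infty_t(L^3\cap L^4)}+\|\ell_n\|_{L^8_tL^4_x}\le\tfrac1n .\notag
\end{gather}
In particular $\|u_n(t)\|_3\le C$ for $t\ge T_n$, with $C$ independent of $n$. Choose $t_n\ge T_n+n$ such that $d(w_n(t_n))>\delta$ and
$$
\|e^{i(t-T_n)\Delta}w_n(T_n)\|_4\le\tfrac1n\qquad\text{for all }t\ge t_n-n .
$$

We use the two Duhamel formulas
\begin{align*}
w_n(t)&=e^{i(t-T_n)\Delta}w_n(T_n)+i\int_{T_n}^te^{i(t-s)\Delta}(|u_n|^2u_n)(s)\,ds\\
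&=-i\int_t^{+\infty}e^{i(t-s)\Delta}(|u_n|^2u_n)(s)\,ds .
\end{align*}
The second holds weakly, because $e^{-it\Delta}w_n(t)\wto0$. Apply $e^{i\tau\Delta}$ to the first formula if $\tau>0$, and to the second if $\tau<0$. The dispersive estimate shows that, for $t\ge t_n-n$ and $\tau\neq0$,
\begin{equation}\label{E:nonrad}
e^{i\tau\Delta}w_n(t)=A_n+B_n,\qquad\|A_n\|_\infty\le C|\tau|^{-1/2},\quad\|B_n\|_4\le\tfrac1n .
\end{equation}

\textit{Step 1. A nonzero weak limit.}
Suppose that $w_n(\cdot+x_n,t_n)\wto0$ for every sequence $x_n$. Then also $(e^{i\tau_n\Delta}w_n(t_n))(\cdot+x_n)\wto0$ for all sequences $x_n$ and $\tau_n\ge0$. Indeed, this follows from the strong continuity of the free flow along subsequences where $\tau_n$ converges, and from \eqref{E:nonrad} where $\tau_n\to+\infty$. By Lions' lemma,
$$
\sup_{\tau\ge0}\|e^{i\tau\Delta}w_n(t_n)\|_4\to0 .
$$
By \eqref{E:interp} and Proposition \ref{P:sd}, $u_n$ scatters for large $n$, which is false. So, along a subsequence, $w_n(\cdot+x_n,t_n)\wto U_0\ne0$ in $H^1$ for some $x_n$.

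\textit{Step 2. The limit scatters in neither direction.}
On $[-n,+\infty)$, the functions $w_n(\cdot+x_n,t_n+t)$ are uniformly bounded in $H^1$ and uniformly Lipschitz in $t$ with values in $H^{-1}$. Along a further subsequence they converge weakly in $H^1$, for each $t\in\R$, to some $U(t)$. By Rellich's theorem and the smallness of $\ell_n$ in $L^4$, the limit $U\in L^\infty_tH^1_x$ solves \eqref{E:NLS}. It is therefore the $H^1$ solution with data $U_0$. By \eqref{E:nonrad},
$$
\|e^{i\tau\Delta}U(t)\|_\infty\le C|\tau|^{-1/2}\qquad\text{for all }t\text{ and all }\tau\ne0 .
$$
Take $\tau=-t$. If $e^{-it\Delta}U(t)$ converged in $H^1$ as $t\to+\infty$ or as $t\to-\infty$, the limit would be $0$. This would force $M[U]=0$.

\textit{Step 3. The limit is the soliton.}
By \eqref{E:wn}, $M[U_0]\le M_Q$ and $G[U_0]\le G_Q$. The remainder $r_n=w_n(\cdot+x_n,t_n)-U_0$ obeys the same bounds up to $o(1)$. So $E[r_n]\ge0$ for large $n$, by \eqref{E:GN}. The Brezis--Lieb lemma gives
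$$
E[w_n(t_n)]=E[U_0]+E[r_n]+o(1),
$$
and hence $E[U_0]\le E_Q$. By Step 2 and Theorem \ref{T:known}, $d(U_0)=0$. Then $\|U_0\|_{H^1}\ge\limsup\|w_n(t_n)\|_{H^1}$ by \eqref{E:wn}, so $r_n\to0$ in $H^1$. This contradicts $d(w_n(t_n))>\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{I:scat}]
If $u$ scatters, use \eqref{E:mzero}. Suppose that $u$ does not scatter and $\Lambda\le1$, and normalize $u$. Proposition \ref{P:trap} applies for every $\delta$, so $d(w(t))\to0$. By \eqref{E:dec3}, $e=E_Q$, that is, $\Lambda=1$.
\end{proof}

\section{Rigidity near the soliton}\label{S:rigidity}

The next proposition is a modulation argument of the kind used in \cite{Sch,B2,NS}. The point to observe is that the perturbation needs to be small only in $L^3$. Its mass and energy may be large.

\begin{proposition}[Convergence to a soliton]\label{P:asymp}
There is $\delta_1>0$ such that the following holds. If $u$ is an $H^1$ solution on $[0,+\infty)$ and
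$$
\limsup_{t\to+\infty}\ \inf_{\theta,y}\|u(t)-e^{i\theta}Q(\cdot-y)\|_3<\delta_1 ,
$$
then \eqref{E:resolution} holds for some $\omega$, $\xi$ and some $C^1$ functions $\theta$, $y$ with $\dot\theta\to\omega+|\xi|^2$ and $\dot y\to2\xi$.
\end{proposition}

\begin{proof}
Implicit constants in this proof are absolute. Write $\sigma=(\omega,\xi)$. By the implicit function theorem in $L^3$, there is $T$ such that, for $t\ge T$,
$$
u(x,t)=e^{i\theta(t)}\big(\Phi_{\sigma(t)}+r(t)\big)(x-y(t)),\qquad|\sigma-(1,0)|+\|r\|_3\lesssim\delta_1 ,
$$
where $r(t)$ is $\Omega$-orthogonal to the eight functions \eqref{E:tangent} at $\sigma(t)$. The parameters are $C^1$ because $u\in C^1_tH^{-1}$. Put $\Phi=\Phi_{\sigma(t)}$, $\nu_1=\dot\theta-\omega-|\xi|^2$ and $\nu_2=\dot y-2\xi$. Then
\begin{equation}\label{E:r}
\partial_tr=\cA_\sigma r-i\nu_1r+\nu_2\cdot\nabla r-\big(\dot\sigma\cdot\partial_\sigma\Phi+i\nu_1\Phi-\nu_2\cdot\nabla\Phi\big)+i\mathcal N ,
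\end{equation}
where
\begin{gather*}
\cA_\sigma r=i\big(\Delta r-(\omega+|\xi|^2)r+2|\Phi|^2r+\Phi^2\bar r\big)+2\xi\cdot\nabla r,\\
\mathcal N=2\Phi|r|^2+\bar\Phi r^2+|r|^2r .
\end{gather*}

The operator $\cA_\sigma$ is skew-symmetric for $\Omega$ and preserves the span of \eqref{E:tangent}. So $\cA_\sigma r$ drops out when we differentiate the orthogonality conditions. With $\nu=|\dot\sigma|+|\nu_1|+|\nu_2|$, we obtain
$$
\nu\lesssim\nu\|r\|_3+\int e^{-|x|/2}\big(|r|^2+|r|^3\big)\,dx .
$$
By H\"older's inequality and the smallness of $\|r\|_3$,
\begin{equation}\label{E:nu}
\nu\lesssim\|r\|_3^2,\qquad\nu\lesssim\|r\|_6^2,\qquad\text{and hence}\quad\nu\lesssim\delta_1\|r\|_6 .
\end{equation}
We may thus rewrite \eqref{E:r} as
$$
\partial_tr=\cA r+i\alpha r+\beta\cdot\nabla r+f,\qquad\alpha=1-\dot\theta,\quad\beta=\dot y .
$$
Here $|\alpha|+|\beta|\lesssim\delta_1$. Using $\|f_1f_2f_3\|_{6/5}\le\|f_1\|_3\|f_2\|_3\|f_3\|_6$, we also have
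$$
\|f\|_{6/5}\lesssim\delta_1\|r\|_6,\qquad\|\nabla f\|_{6/5}\lesssim\delta_1\|r\|_{W^{1,6}} .
$$

Let $I=[T,T']$. We first estimate $P_dr$. By the orthogonality conditions at $\sigma(t)$, its component in the generalized kernel of $\cA$ is $O(\delta_1\|r\|_6)$. The other two components are multiples of $b_\pm=\Omega(r,Y_\mp)$, which satisfy
$$
\dot b_\pm=\pm e_0b_\pm+O(\delta_1\|r\|_6),\qquad|b_\pm|\lesssim\delta_1 .
$$
Integrate the equation for $b_-$ forward from $T$, and that for $b_+$ backward from $T'$. This gives
$$
\|P_dr\|_{L^2_IL^6}\lesssim\delta_1+\delta_1\|r\|_{L^2_IL^6}.
$$
For small $\delta_1$, Proposition \ref{P:Bec} now yields $\|r\|_{L^2_IL^6}\lesssim1+\|r(T)\|_2$.

The derivative $\partial_kr$ solves the same linear equation, with forcing $\partial_kf+i\,\partial_k(Q^2)(2r+\bar r)$. Integration by parts shows that $\|P_d\partial_kr\|_6\lesssim\|r\|_6$. A second application of Proposition \ref{P:Bec} gives $\|\nabla r\|_{L^2_IL^6}\lesssim1+\|r(T)\|_{H^1}$. Letting $T'\to+\infty$, we conclude that
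$$
r\in L^2\big([T,+\infty);W^{1,6}\big).
$$

By \eqref{E:nu}, $\nu$ belongs to $L^1_t\cap L^2_t$, so $\sigma(t)$ converges. Let $W=e^{i\theta}\Phi(\cdot-y)$. Then
$$
\|(i\partial_t+\Delta)(u-W)\|_{W^{1,6/5}}\lesssim\|r\|_{W^{1,6}}+\nu\in L^2_t .
$$
By the endpoint Strichartz estimate, $e^{-it\Delta}(u-W)(t)$ converges in $H^1$. Since $W(t)$ is bounded in $L^1\cap L^2$, we have $e^{-it\Delta}W(t)\wto0$, so the limit is $\phi_+$. This proves \eqref{E:resolution}. Finally, $\|r\|_3\to0$, so $\nu\to0$ by \eqref{E:nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}\eqref{I:sol}]
If \eqref{E:resolution} holds, Lemma \ref{L:dec} shows that $(m,p,e)=(M,P,E)[\Phi_{\omega,\xi}]$. This gives $\Lambda=1$ and the stated values of $\omega$ and $\xi$.

Choose $\delta$ so small that $\|f\|_{H^1}\le\delta$ implies $\|f\|_3\le\delta_1/2$. Let $\epsilon$ be given by Proposition \ref{P:trap}, and put $\epsilon_*=\epsilon/E_Q$. If $1\le\Lambda<1+\epsilon_*$, then $u$ does not scatter, and we may normalize it. Proposition \ref{P:trap} and the decay of $\|e^{it\Delta}\phi_+\|_3$ give the hypothesis of Proposition \ref{P:asymp}. The conclusion of that proposition is preserved by scaling and boosts.
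\end{proof}

\section{Radial solutions and data with an outgoing part}\label{S:ext}

\begin{proof}[Proof of Theorem \ref{T:radial}]
Constants may depend on $u$, and we abbreviate $G[u(t)]$ to $G(t)$.

\textit{Step 1. Proof of \eqref{E:loc}.}
As in \cite{T04}, we separate incoming and outgoing waves. The $H^1$ bound assumed there is replaced by \eqref{E:window}.

For a radial function $f$, let $f^\flat(r)=rf(|r|)$, $r\in\R$. This map intertwines $e^{it\Delta}$ with $e^{it\partial_r^2}$ and preserves the $L^2$ and $H^1$ norms up to a constant. Let $n=(|u|^2u)^\flat=r^{-2}|u^\flat|^2u^\flat$. Hardy's inequality and the one-dimensional bound $\|u^\flat\|_\infty^2\lesssim\|u^\flat\|_2\|u^\flat\|_{H^1}$ give, for $\rho\ge1$,
\begin{equation}\label{E:n}
\|n\|_{L^1(\R)}\lesssim\|u/|x|\|_2\|u\|_4^2\lesssim1+G,\qquad\|n\|_{H^1(r>\rho)}\lesssim\rho^{-2}(1+G).
\end{equation}

Fix $\lambda\in(0,1)$ and a smooth function $\kappa:\R\to[0,1]$ with $\kappa(\zeta)=0$ for $\zeta\le\lambda$ and $\kappa(\zeta)=1$ for $\zeta\ge2\lambda$. Let $R\ge4$, and let $h\in C_c^\infty((R,+\infty))$ with $\|h\|_2=1$. Write $h=h_++h_-+h_0$, where $h_\pm=\kappa(\mp i\partial_r)h$. For $s\ge0$, put $\rho(s)=R/2+\lambda s$.

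The kernel of $e^{\pm is\partial_r^2}\kappa(\mp i\partial_r)$ is an oscillatory integral with phase $(r-r')\zeta\mp s\zeta^2$, over $\pm\zeta\ge\lambda$. If $r\le\rho(s)$ and $r'>R$, the $\zeta$-derivative of the phase has modulus at least $r'/2+s|\zeta|$. Repeated integration by parts bounds the kernel and its $r$-derivative by $C_\lambda(r'+s)^{-3}$. Hence
\begin{equation}\label{E:prop}
|e^{\pm is\partial_r^2}h_\pm(r)|+|\partial_re^{\pm is\partial_r^2}h_\pm(r)|\le C_\lambda(R+s)^{-2}\qquad\text{for }r\le\rho(s).
\end{equation}
Split $n$ with a smooth cutoff that equals $1$ for $r\le\rho(s)/2$ and $0$ for $r\ge\rho(s)$. For the first piece, move the derivative onto the test function and use \eqref{E:prop}. For the second, use Cauchy--Schwarz. By \eqref{E:n}, at any time $t'$,
\begin{equation}\label{E:pair}
\big|\la\partial_rn(t'),e^{\pm is\partial_r^2}h_\pm\ra\big|\le C_\lambda(R+s)^{-2}(1+G(t')).
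\end{equation}

The two Duhamel formulas give
\begin{align*}
\la\partial_rw^\flat(t),h_+\ra&=-i\int_0^{+\infty}\la\partial_rn(t+s),e^{is\partial_r^2}h_+\ra\,ds,\\
\la\partial_rw^\flat(t),h_-\ra&=\la\partial_rw^\flat(0),e^{-it\partial_r^2}h_-\ra+i\int_0^t\la\partial_rn(t-s),e^{-is\partial_r^2}h_-\ra\,ds .
\end{align*}
By \eqref{E:pair} and \eqref{E:window}, both integrals are at most $C_\lambda/R$ in modulus. The remaining term tends to $0$ as $t\to+\infty$, uniformly in $h$. To see this, approximate $\partial_rw^\flat(0)$ in $L^2$ by compactly supported functions and use \eqref{E:prop}. Finally, $h_0$ has frequencies $|\zeta|\le2\lambda$, so $|\la\partial_rw^\flat(t),h_0\ra|\le C\lambda$.

Taking the supremum over $h$, we find
$$
\limsup_{t\to+\infty}\|\partial_rw^\flat(t)\|_{L^2(R,\infty)}\le C\lambda+C_\lambda/R .
$$
Since $\|\nabla w\|_{L^2(|x|>R)}\lesssim\|\partial_rw^\flat\|_{L^2(R,\infty)}+R^{-1}\|w\|_2$, we obtain \eqref{E:loc} by letting first $R\to+\infty$ and then $\lambda\to0$.

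\textit{Step 2. The time average.}
Let $\chi\in C_c^\infty(\{|x|<2\})$ equal $|x|^2$ on the unit ball, and put $z_R(t)=R^2\int\chi(x/R)|u|^2\,dx$. The usual localized virial identity (see \cite{HR08}) gives $|z_R'|\lesssim R\,G^{1/2}$ and
$$
z_R''=\int_{|x|\le R}\big(8|\nabla u|^2-6|u|^4\big)+O\Big(\int_{R<|x|<2R}|\nabla u|^2+|u|^4+R^{-2}|u|^2\Big).
$$
Let $o_R(1)$ denote any function of $t$ whose modulus has an upper limit, as $t\to+\infty$, that tends to $0$ as $R\to+\infty$. The radiation tends to zero in $L^4$ and in $H^1_{\rm loc}$. By \eqref{E:loc} and the radial inequality
$$
\|w\|_{L^4(|x|>R)}^4\lesssim R^{-2}\|w\|_2^3\|\nabla w\|_{L^2(|x|>R)},
$$
the exterior norms of $\nabla w$ in $L^2$ and of $w$ in $L^4$ are $o_R(1)$. Together with \eqref{E:dec3}, this yields
$$
z_R''=8G[w]-6\|u\|_4^4+o_R(1)(1+G)=16e-2\|u\|_4^4+o_R(1)(1+G).
$$
Integrate from $0$ to a good time in $[T,T+1]$, divide by $T$, and use \eqref{E:window}. Letting $T\to+\infty$ and then $R\to+\infty$ gives $\bar N=8e$.

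\textit{Step 3. The criteria.}
For radial solutions $p=0$, so $\Lambda M_Q\|Q\|_4^4=m\bar N\le M[u]\bar N$. Also $\bar N=0$ if $u$ scatters. Both criteria now follow from Theorem \ref{T:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:data}]
Suppose that $u$ exists for all positive times. Here $C$ depends only on $A$. Apply \eqref{E:cook} to $\varphi$ and to $\Delta\varphi$, and use \eqref{E:window}. This gives
$$
|\la\phi_+-u_0,\varphi\ra|+|\la\nabla(\phi_+-u_0),\nabla\varphi\ra|\le C\eta .
$$
Since $M[\phi_+]\ge2\Rea\la\phi_+,\varphi\ra-M[\varphi]$, we get $m\le M[v_0]+C\eta$. In the same way,
$$
e\le\tfrac12G[v_0]-\tfrac14\|u_0\|_4^4+C\eta\le E[v_0]+C\eta ,
$$
where the last step uses $\|\varphi\|_\infty\le\eta$. As $m$ and $e$ are nonnegative,
$$
\Lambda M_QE_Q\le me\le M[v_0]E[v_0]+C\eta .
$$
Take $\eta$ so small that $C\eta<\delta M_QE_Q$, and apply Theorem \ref{T:main}.
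\end{proof}

\end{document}
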